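\documentclass[a4paper,11pt]{amsart}
\title[Rotation speeds along minimal laminations]{Rotation speeds along minimal laminations and the Franks--Misiurewicz problem in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{noitemsep}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
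\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Db}{\overline{\mathbf{D}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lam}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}^{\mathrm{erg}}_{\vartheta>0}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\rote}{\operatorname{rot}_{\mathrm{erg}}}
\newcommand{\rotp}{\operatorname{rot}_{\mathrm{per}}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lag}{\operatorname{lag}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{abstract}
Using the bounded deviations obtained by Guih\'eneuf and Tal, we show that a homeomorphism of a closed surface of genus $g\ge2$, isotopic to the identity, cannot twist along the lamination of a minimal non-closed class. Consequently, in zero entropy, at most $g$ ergodic rotation vectors have irrational direction, and the ergodic rotation set is that of a flow. This extends a theorem of Katok to homeomorphisms and solves the ergodic Franks--Misiurewicz problem in higher genus. On the torus, the same argument answers a question of Addas-Zanata and Liu.
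\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article compares the rotation vectors of surface homeomorphisms with those of flows. The guiding question, raised by Franks and Misiurewicz for the torus, is whether a homeomorphism without rotational chaos can do more than a flow. We answer it, for rotation vectors of ergodic measures, on every closed orientable surface of genus $g\ge 2$. The main case is that of orbits following a minimal geodesic lamination, for which Guih\'eneuf and Tal recently proved bounded deviations \cite{GT2}.

On $\T^2$, Franks and Misiurewicz \cite{FM} classified the rotation sets of flows, and conjectured that homeomorphisms produce no new type of segment. Avila found a counterexample (see the introduction of \cite{KPS}), but parts of the conjecture were proved. By Le Calvez and Tal \cite{LCT}, a rational point of a rotation segment with irrational slope is one of its endpoints. By Koropecki, Passeggi and Sambarino \cite{KPS}, an extension of an irrational circle rotation has a single rotation vector. Segments with irrational slope and a rational endpoint are realised by slowing down a linear flow near a point, and it has remained unclear how far a general example can be from this model \cite{Dav,AZL}.

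In higher genus, the situation for flows is described by a theorem of Katok \cite{Kat}. Under mild assumptions on the singularities, a flow has at most $g$ ergodic measures besides those carried by fixed points and closed orbits, and their rotation vectors are linearly independent. Thus a flow can twist around a closed curve, which gives a whole interval of ergodic rotation vectors, but it cannot twist in an irrational direction. The reason is that an invariant measure of a flow is determined by the measure it induces on transversals. This argument is not available for a homeomorphism.

Let us summarise what is known for homeomorphisms; definitions are given in Section~\ref{SecPrelim}. Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GSGL} attach to an ergodic measure $\mu$ a rotation speed $\vartheta_\mu$. If it is positive, typical orbits follow \emph{tracking geodesics}, which equidistribute to an ergodic measure $\nu_\mu$ of the geodesic flow. These measures $\mu$ fall into \emph{chaotic}, \emph{closed} and \emph{minimal non-closed} classes. Chaotic classes force positive entropy, and the rotation vectors of the other classes lie on at most $3g-3$ lines. By \cite{GT2}, a minimal non-closed class only uses half of each of its lines. These results do not say which subsets of the half-lines occur, and in particular they allow a whole interval of speeds.

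\subsection{Main results}

Let $S$ be a closed orientable surface of genus $g\ge2$ with a hyperbolic metric, and let $\Homeo_0(S)$ be the group of its homeomorphisms that are isotopic to the identity. For $f\in\Homeo_0(S)$, we write $\rote(f)$ and $\rotp(f)$ for the subsets of $H_1(S,\R)$ formed by the rotation vectors of ergodic measures and of periodic orbits. A vector has \emph{irrational direction} if it is not in $\R H_1(S,\Z)$.

\subsubsection*{Rigidity of the rotation speed}

Our first result says that in a minimal non-closed class, the direction determines the speed.

\begin{theo}\label{ThSpeed}
Let $f\in\Homeo_0(S)$ and let $\mu_1,\mu_2$ be measures of a minimal non-closed class. If $\nu_{\mu_1}=\nu_{\mu_2}$, then $\vartheta_{\mu_1}=\vartheta_{\mu_2}$.
\end{theo}

No assumption is made on the regularity, the recurrence or the fixed points of $f$. The closest earlier result is the theorem of \cite{KPS} quoted above, which concerns torus maps without periodic points.

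Theorem~\ref{ThSpeed} gives Katok's bound for homeomorphisms. Denote by $P(f)$ the set of rotation vectors of the measures of all minimal non-closed classes.

\begin{theo}\label{ThKatok}
For any $f\in\Homeo_0(S)$, the set $P(f)$ consists of at most $g$ vectors, which are linearly independent and have irrational direction. If $\rho\in\rote(f)\setminus P(f)$ has irrational direction, then $f$ has positive entropy and $[0,\rho]\subset\overline{\rotp(f)}$.

In particular, if $f$ has zero entropy, then at most $g$ elements of $\rote(f)$ have irrational direction.
\end{theo}

The bound is attained by flows. It cannot be turned into a bound on the number of measures: the time-one map of a suspension flow with roof $1$ has uncountably many ergodic measures.

In the conservative case, rational directions can be included.

\begin{corollary}\label{CoroCons}
If $f\in\Homeo_0(S)$ preserves a probability measure $\lambda$ with full support, then $[0,\rho]\subset\overline{\rotp(f)}$ for all $\rho\in\rote(f)$, with at most $g$ exceptions.
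\end{corollary}

Guih\'eneuf, Le Calvez and Passeggi \cite{GLCP} proved this, without exceptions, when the rotation vector of $\lambda$ is in $\R H_1(S,\Z)$. Minimal translation flows show that exceptions occur in general.

\subsubsection*{Comparison with flows}

The next statement solves the higher genus Franks--Misiurewicz problem for ergodic rotation vectors. Tildes denote lifts to the universal cover.

\begin{theo}\label{ThFlow}
Suppose that $f\in\Homeo_0(S)$ has no chaotic class, for instance that it has zero entropy. Then $\rote(f)$ is compact, and there is a continuous flow $(\varphi_t)$ on $S$ such that
\[\rote(f)=\rote(\varphi_1).\]
Moreover, for every ergodic measure $\mu$ of $f$ and every lift $\wt x$ of $\mu$-almost every point, there is $\wt y$ such that $d\big(\wt f^n(\wt x),\wt\varphi_n(\wt y)\big)=o(|n|)$.
\end{theo}

Surface flows have zero entropy \cite{You}, so the ergodic rotation sets of zero entropy elements of $\Homeo_0(S)$ are exactly those of flows. We make no claim about the Misiurewicz--Ziemian rotation set, nor about the smoothness of the flow.

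\subsubsection*{Segments with irrational slope on the torus}

Let $F$ be a lift of $f\in\Homeo_0(\T^2)$ to the plane and $\rot(F)$ its rotation set \cite{MZ}. Through a branched cover, Theorem~\ref{ThKatok} gives the following.

\begin{corollary}\label{CoroTorus}
If $\rot(F)$ is a segment with irrational slope containing a rational point, then the rotation vector of any ergodic measure of $f$ is an endpoint of this segment.
\end{corollary}

Suppose that $\rot(F)=[0,v]$. Deviations are then bounded in the direction orthogonal to $v$ \cite{SST} and in the direction $-v$ \cite{LT}. Addas-Zanata and Liu asked whether, for non-wandering $f$, they are always \emph{unbounded} in the direction $v$ \cite[Question~1]{AZL}. They proved it for a class of diffeomorphisms preserving a foliation, and to our knowledge the general case was open.

\begin{theo}\label{ThUnbounded}
Let $f\in\Homeo_0(\T^2)$ be non-wandering, with $\rot(F)=[0,v]$ for some $v\ne0$ of irrational slope. Then
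\[\sup_{z\in\R^2,\ n\ge0}\ \big\langle F^n(z)-z-nv,\,v\big\rangle=+\infty.\]
\end{theo}

\begin{rem}
The non-wandering hypothesis cannot be dropped. A counterexample is the suspension of a Denjoy homeomorphism, slowed down so as to have a fixed point in the wandering strip.
\end{rem}

\subsection{Proof strategy and plan of the paper}

Section~\ref{SecPrelim} states the results that we use from \cite{GSGL,GT2}.

The idea we take from \cite{GT2} is that a typical orbit of a minimal non-closed class is a barrier for all other orbits, so that typical orbits are ordered like the leaves that they follow. In Section~\ref{SecOvertake} we deduce that an orbit can only overtake another one on the side prescribed by their leaves (Proposition~\ref{PropSeparate} and Lemma~\ref{LemWinding}). Now if $x$ is faster than $y$, the overtaking happens during a bounded interval of time. The side on which it happens is then locally constant when $x$ varies in a suitable compact set of positive measure. We get a contradiction by taking $x$ and $y$ on the same leaf and moving $x$ to either side. Winding numbers of pairs of orbits are a classical tool (see \cite{GG}). Windings of arcs are also used in \cite{KPS}, but there they are measured in compact annular fibres, which do not exist in our setting.

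Section~\ref{SecKatok} proves Theorem~\ref{ThKatok}, by combining Theorem~\ref{ThSpeed} with Katok's homological argument. It also treats closed classes, using a theorem of Handel \cite{Han} and, as in \cite{GLCP}, the Poincar\'e--Birkhoff theorem in an annular cover. The flow of Theorem~\ref{ThFlow} is built in Section~\ref{SecFlow}, by a time change of the type studied by Oxtoby \cite{Oxt}.

Section~\ref{SecTorus} deals with the torus. To prove Theorem~\ref{ThUnbounded} we repeat the overtaking argument. The leaves are replaced by the level sets of an invariant function, constructed in the spirit of \cite{Jag,KPR}.

\section{Notations and preliminaries}\label{SecPrelim}

We identify the universal cover of $S$ with the Poincar\'e disc $\D\subset\C$, and denote by $\G$ the deck group. If $\wt\gamma$ is an oriented geodesic, $L(\wt\gamma)$ is the open half-plane on its left, $V_C(\wt\gamma)$ is its closed $C$-neighbourhood, and $\pr_{\wt\gamma}:\D\to\R$ is the orthogonal projection, read in an arclength parameter. The geodesic flow on $T^1S$ is $(\psi_s)$.

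Fix $f\in\Homeo_0(S)$ and an isotopy $(f_t)_{t\in[0,1]}$ from the identity to $f$, extended to $t\in\R$ by $f_{t+1}=f_t\circ f$. Its lift $(\wt f_t)$ commutes with $\G$, and moves points by a bounded distance for $t\in[0,1]$. Hence it extends by the identity on $\partial\D$ to an isotopy of $\Db$. We set $\wt f=\wt f_1$. The \emph{rotation vector} $\rho(\mu)$ of an invariant probability measure is defined by duality: its pairing with a closed $1$-form $\eta$ is the $\mu$-average of the integrals of $\eta$ along the paths $(f_t(x))_{t\in[0,1]}$. By Lefschetz--Nielsen theory $\wt f$ has a fixed point, so $0\in\rotp(f)$.

\subsection{Tracking geodesics}

\begin{theorem}[{\cite[Lemma 1.6 and Theorems B, C, D]{GSGL}}]\label{ThTrack}
Let $\mu$ be an ergodic measure of $f$. There is $\vartheta_\mu\ge0$ such that $d(\wt x,\wt f^n(\wt x))/|n|\to\vartheta_\mu$ as $|n|\to\infty$, for $\mu$-a.e.~$x$. If $\vartheta_\mu>0$, then:
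\begin{enumerate}
\item for every lift $\wt x$ of $\mu$-a.e.~$x$ there is a geodesic $\wt\gamma_{\wt x}$, depending on $\wt x$ in a Borel way, such that $\wt\gamma_{\wt x}(0)$ is the projection of $\wt x$ and $d\big(\wt f^n(\wt x),\wt\gamma_{\wt x}(n\vartheta_\mu)\big)=o(|n|)$;
\item for $\mu$-a.e.~$x$, the projection $\gamma_x$ of $\wt\gamma_{\wt x}$ equidistributes to an ergodic measure $\nu_\mu$ of the geodesic flow, and is dense in its support $\dot\Lambda_\mu$;
\item if almost every $\gamma_x$ is simple, the projection $\Lambda_\mu\subset S$ of $\dot\Lambda_\mu$ is a minimal geodesic lamination.
\end{enumerate}
\end{theorem}

Let $\M(f)$ be the set of ergodic measures with $\vartheta_\mu>0$. If $\nu$ is invariant under the geodesic flow, define $[\nu]\in H_1(S,\R)$ by $\langle\eta,[\nu]\rangle=\int\eta(v)\dd\nu(v)$. A closed $1$-form lifts to the differential of a Lipschitz function, so (1) and (2) give
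\begin{equation}\label{EqRho}
\rho(\mu)=\vartheta_\mu[\nu_\mu].
\end{equation}
Similarly, $\rho(\mu)=0$ if $\vartheta_\mu=0$.

\begin{definition}
A measure $\mu\in\M(f)$ is \emph{chaotic}, or belongs to a chaotic class, if a geodesic of $\dot\Lambda_\mu$ crosses a geodesic of $\dot\Lambda_{\mu'}$ for some $\mu'\in\M(f)$, possibly equal to $\mu$. Otherwise $\Lambda_\mu$ is a minimal lamination, and the \emph{class} of $\mu$ is the set of measures having this lamination. The class is \emph{closed} if $\Lambda_\mu$ is a closed geodesic, and \emph{minimal non-closed} if not.
\end{definition}

\begin{theorem}[{\cite[Theorems E and F]{GSGL}}]\label{ThChaos}
There are finitely many non-chaotic classes, and their laminations are pairwise disjoint. If $\mu$ is chaotic, then $f$ has positive entropy and $[0,\rho(\mu)]\subset\overline{\rotp(f)}$.
\end{theorem}

We will need to transfer negligible sets between $\mu$ and $\nu_\mu$.

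\begin{lemma}\label{LemNull}
Let $\mu\in\M(f)$ and let $E\subset T^1S$ be a Borel set invariant under the geodesic flow. Then $\nu_\mu(E)=\mu\{x\mid\dot\gamma_x(0)\in E\}$.
\end{lemma}

\begin{proof}
Set $\xi(x)=\dot\gamma_x(0)$ and $\tau(x)=\pr_{\wt\gamma_{\wt x}}(\wt f(\wt x))$. The function $\tau$ is bounded and $\xi(f(x))=\psi_{\tau(x)}\xi(x)$. Its Birkhoff sums are $\tau_n(x)=\pr_{\wt\gamma_{\wt x}}(\wt f^n(\wt x))=n\vartheta_\mu+o(n)$, so $\int\tau\dd\mu=\vartheta_\mu$.

For a continuous function $u$ on $T^1S$, the Birkhoff sums of $x\mapsto\int_0^{\tau(x)}u(\psi_s\xi(x))\dd s$ are $\int_0^{\tau_n(x)}u(\psi_s\xi(x))\dd s$. By equidistribution,
\[\int_S\int_0^{\tau(x)}u(\psi_s\xi(x))\dd s\dd\mu(x)=\vartheta_\mu\int u\dd\nu_\mu.\]
Both sides define finite signed measures, so the identity holds for $u=\mathbf 1_E$. It reads $\int_{\xi^{-1}(E)}\tau\dd\mu=\vartheta_\mu\nu_\mu(E)$. As $\xi^{-1}(E)$ is $f$-invariant, it has measure $0$ or $1$, and the lemma follows.
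\end{proof}

\subsection{Bounded deviations}

Let $\Lambda$ be the lamination of a minimal non-closed class, and $S_\Lambda$ the smallest subsurface with geodesic boundary that contains it.

\begin{theorem}[{\cite[Theorems A, B and E]{GT2}}]\label{ThGT}
The lamination $\Lambda$ is orientable. For any $\mu$ in the class and $\mu$-a.e.~$z$, there are $C>0$ and a closed set $X\subset S$ with empty interior\footnote{The set $X$ is constructed, as a closed set, in \cite[Section 4.2]{GT2}.} such that every loop of $S_\Lambda$ is freely homotopic to a loop of $X$, and such that the following holds for every lift $\wt\gamma$ of $\gamma_z$, every $y\in\D$ and every $n\ge0$.
\begin{enumerate}
\item Let $\wt X$ be the preimage of $X$ in $\D$. It is impossible that $y$ belongs to a component of $\D\setminus\wt X$ lying on the left of $V_C(\wt\gamma)$, while $\wt f^n(y)$ belongs to a component lying on its right.
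\item We have $\pr_{\wt\gamma}(\wt f^n(y))-\pr_{\wt\gamma}(y)\ge-C$.
\end{enumerate}
\end{theorem}

Reversing the orientation of $S$ gives (1) with left and right exchanged, for a possibly different pair $(C,X)$.

By orientability, the unit vectors tangent to $\Lambda$ form two opposite minimal sets of the geodesic flow. All measures of the class have the same one as $\dot\Lambda_\mu$. Indeed, otherwise some orbit would go from near the positive end of $\wt\gamma$ to near its negative end, contradicting (2). We denote this set by $\dot\Lambda$ and orient the leaves accordingly.

Let $\wt\Lambda$ be the preimage of $\Lambda$ in $\D$. We call a leaf of $\wt\Lambda$ \emph{regular} if it is not a side of a component of $\D\setminus\wt\Lambda$. The following facts are standard \cite[Section 4]{CB}: all leaves but countably many are regular, and a regular leaf is accumulated by other leaves on both sides and shares no endpoint with another leaf. Since no leaf is closed in $S$, Lemma~\ref{LemNull} shows that the points whose tracking geodesic belongs to a given countable set of leaves are negligible. In particular, almost every tracking geodesic is regular.

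\section{Orbits on the same leaf do not overtake each other}\label{SecOvertake}

In this section $\Lambda$ is the lamination of a minimal non-closed class. All points are taken in $\Db$, so we omit the tildes on them.

\subsection{Separating the ends of two leaves}

\begin{prop}\label{PropSeparate}
Let $\ell$ and $\ell'$ be distinct regular leaves of $\wt\Lambda$. There are neighbourhoods $A$ and $B$ in $\Db$, of the endpoints of $\ell$ and of the endpoints of $\ell'$ respectively, such that $\wt f^n(A)\cap B=\emptyset$ for all $n\in\Z$.
\end{prop}

\begin{proof}
Fix a typical point for which Theorem~\ref{ThGT} holds with both orientations of $S$. The leaf $\ell$ is accumulated by leaves on the side of $\ell'$. Those that are close enough to $\ell$ separate the closures of $\ell$ and $\ell'$ in $\Db$. This is an open condition, so by minimality it holds for some lift $\wt\gamma$ of the tracking geodesic of our typical point.

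Let $\zeta$ be an endpoint of $\ell$ and $\zeta'$ an endpoint of $\ell'$. There are only four such pairs, so it suffices to find neighbourhoods $N$ of $\zeta$ and $N'$ of $\zeta'$ with $\wt f^n(N)\cap N'=\emptyset$ for all $n$. We may suppose that $\zeta$ is on the left of $\wt\gamma$. We treat $n\ge0$; for $n\le0$, exchange $\zeta$ with $\zeta'$ and left with right.

Let $C$ and $X$ be given by Theorem~\ref{ThGT}. As $\Lambda$ lies in the interior of $S_\Lambda$, some closed geodesic $c$ of $S_\Lambda$ crosses it. Choose a loop of $X$ freely homotopic to $c$. There is $D>0$ such that, for each lift $\wt c$ of $c$, some lift of this loop is contained in $V_D(\wt c)$ and joins the ends of $\wt c$. Thus $\wt X$ separates the two components of $\D\setminus V_D(\wt c)$.

Every half-leaf is dense in $\Lambda$, so it crosses $c$ infinitely often, and by compactness the angles of these crossings are bounded away from $0$. Hence there are lifts of $c$ that cross $\ell$ and converge to $\zeta$. Choose one, $\wt c$, such that the $D$-neighbourhood of the half-plane that it bounds on the side of $\zeta$ lies on the left of $V_C(\wt\gamma)$. Let $N$ be the component of $\D\setminus V_D(\wt c)$ adjacent to $\zeta$, together with its open arc at infinity. Every component of $\D\setminus\wt X$ meeting $N$ lies on the left of $V_C(\wt\gamma)$. Define $N'$ in the same way on the right.

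Suppose that the open set $\wt f^n(N)\cap N'$ is nonempty for some $n\ge0$. Since $\wt X$ is nowhere dense, this set contains a point $\wt f^n(y)\in\D$ such that neither $y$ nor $\wt f^n(y)$ is in $\wt X$. This contradicts Theorem~\ref{ThGT}(1).
\end{proof}

\subsection{The total winding of two orbits}

The \emph{winding} of a path $(p_u,q_u)$ of pairs of distinct points of $\C$ is the increment of a continuous determination of $\arg(p_u-q_u)$. It is invariant under homotopies with fixed ends among such paths.

Suppose that $\wt f^n(x)$ converges to $\alpha(x)\in\partial\D$ as $n\to-\infty$ and to $\omega(x)\in\partial\D$ as $n\to+\infty$. Then $t\mapsto\wt f_t(x)$ extends continuously to $[-\infty,+\infty]$.

\begin{lemma}\label{LemWinding}
Let $x,y\in\D$ be two such points, and let $J_x\supset\{\alpha(x),\omega(x)\}$ and $J_y\supset\{\alpha(y),\omega(y)\}$ be disjoint closed arcs of $\partial\D$. Suppose that $\{\alpha(x),\omega(x)\}$ and $\{\alpha(y),\omega(y)\}$ have neighbourhoods $A$ and $B$ with $\wt f^n(A)\cap B=\emptyset$ for all $n\in\Z$.

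Then the path $\big(\wt f_t(x),\wt f_t(y)\big)_{t\in[-\infty,+\infty]}$ has the same winding as any path of $J_x\times J_y$ with the same ends.
\end{lemma}

\begin{proof}
We may suppose that $A$ is the trace on $\Db$ of two Euclidean discs centred at $\alpha(x)$ and $\omega(x)$, and that it is disjoint from $J_y$. We make the symmetric assumption on $B$. The sets
\[U=J_x\cup\bigcup_{n\in\Z}\wt f^n(A),\qquad V=J_y\cup\bigcup_{n\in\Z}\wt f^n(B)\]
are disjoint, path connected and $\wt f$-invariant. They contain $x$ and $y$ respectively.

A loop of $U$ has index $0$ around any point of $V$, because this point can be joined to $\partial\D$ without meeting the loop. The same holds with $U$ and $V$ exchanged. So loops of $U\times V$ have zero winding, and there is a function $\Theta$ on $U\times V$ such that any path of $U\times V$ from $P$ to $Q$ has winding $\Theta(Q)-\Theta(P)$.

Let the isotopy act diagonally on pairs. Given $P\in U\times V$, choose a path $\beta$ of $U\times V$ from $(\omega(x),\omega(y))$ to $P$. Its origin is fixed by the isotopy, so the homotopy $(t,u)\mapsto\wt f_t(\beta(u))$ shows that the winding of $(\wt f_t(P))_{t\in[0,1]}$ is the winding of $\wt f\circ\beta$ minus that of $\beta$. This equals $\Theta(\wt f(P))-\Theta(P)$.

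Taking $P=(x,y)$ and summing, the winding over $[-n,n]$ is $\Theta(\wt f^n(P))-\Theta(\wt f^{-n}(P))$. For large $n$, the two remaining pieces of the path lie in $A\times B\subset U\times V$. So the total winding is $\Theta(\omega(x),\omega(y))-\Theta(\alpha(x),\alpha(y))$. We conclude as $J_x\times J_y\subset U\times V$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThSpeed}}

Suppose that $\nu_{\mu_1}=\nu_{\mu_2}$ and $\vartheta_{\mu_1}>\vartheta_{\mu_2}$. Let $\wt\mu_i$ be the lift of $\mu_i$ to $\D$, and write $\ell(x)$ for the oriented leaf $\wt\gamma_x(\R)$.

By Lusin's theorem, there is a $\G$-invariant set $Y$ of full $\wt\mu_2$-measure, made of points with speed $\vartheta_{\mu_2}$ having a tracking geodesic, such that $\ell(Y)$ is $\sigma$-compact. Lemma~\ref{LemNull}, applied to $\mu_2$ and then to $\mu_1$, shows that $\ell(x)\in\ell(Y)$ for $\wt\mu_1$-a.e.~$x$. By Egorov's theorem, there is a compact set $K\subset\D$ with $\wt\mu_1(K)>0$ such that:
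\begin{itemize}
\item for all $x\in K$, the leaf $\ell(x)$ is regular and belongs to $\ell(Y)$;
\item uniformly on $K$, we have $d(x,\wt f^{\pm n}(x))/n\to\vartheta_{\mu_1}$, $\wt f^n(x)\to\omega(x)$ and $\wt f^{-n}(x)\to\alpha(x)$ as $n\to+\infty$.
\end{itemize}
In particular $\alpha$ and $\omega$ are continuous on $K$.

\begin{claim}\label{ClaimSides}
There is $x\in K$ such that every neighbourhood of $x$ in $K$ contains a point whose leaf is on the left of $\ell(x)$, and a point whose leaf is on its right.
\end{claim}

\begin{proof}
Let $(W_j)$ be a countable basis of the topology of $K$. Call a leaf of $\ell(W_j)$ \emph{leftmost} if no leaf of $\ell(W_j)$ lies on its left. Two distinct leftmost leaves of $\ell(W_j)$ lie on the right of each other, so their left half-planes are disjoint. Hence there are countably many of them, and likewise for rightmost leaves. If $x$ fails the claim, then $\ell(x)$ is leftmost or rightmost in some $\ell(W_j)$. Such points form a negligible set.
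\end{proof}

Fix this point $x$, and $y\in Y$ with $\ell(y)=\ell(x)$. Note that $y\notin K$, since the speeds differ. After an isometry of $\D$, the leaf $\ell(y)$ is the diameter from $-1$ to $1$. Let $K'$ be a neighbourhood of $x$ in $K$ on which $\operatorname{Re}\omega>1/2$ and $\operatorname{Re}\alpha<-1/2$. By uniform convergence and because $\vartheta_{\mu_1}>\vartheta_{\mu_2}$, there is $N$ such that for all $x'\in K'$ and all $t\ge N$,
\[\operatorname{Re}\wt f_t(x')>0,\qquad \operatorname{Re}\wt f_{-t}(x')<0,\qquad |\wt f_{\pm t}(x')|\ge|\wt f_{\pm t}(y)|.\]
If $\operatorname{Re}p>0$ and $|q|\le|p|$, then $p-q$ is not a negative real number. So the path $w_{x'}(t)=\wt f_t(x')-\wt f_t(y)$ satisfies
\begin{equation}\label{EqTails}
w_{x'}(t)\notin(-\infty,0]\ \text{ for } t\ge N,\qquad w_{x'}(t)\notin[0,+\infty)\ \text{ for } t\le-N.
\end{equation}
Let $\theta_{x'}$ be the continuous determination of $\arg w_{x'}$ with $\theta_{x'}(-N)\in(0,2\pi)$. The number $\theta_{x'}(N)$ depends continuously on $x'\in K'$.

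Suppose that $\ell(x')$ is on the left of $\ell(y)$. Its endpoints then lie in the open upper half-circle. Take for $J_{x'}$ the arc of this half-circle joining them, and for $J_y$ the closed lower half-circle. By Proposition~\ref{PropSeparate}, Lemma~\ref{LemWinding} applies. We have $\operatorname{Im}(p-q)>0$ on $J_{x'}\times J_y$. So \eqref{EqTails} gives $\theta_{x'}(-\infty)\in(0,\pi)$, and the lemma gives $\theta_{x'}(+\infty)\in(0,\pi)$. Using \eqref{EqTails} again,
\[\theta_{x'}(N)\in(-\pi,\pi).\]

If $\ell(x')$ is on the right of $\ell(y)$, the same argument gives $\theta_{x'}(\pm\infty)\in(\pi,2\pi)$, and hence
\[\theta_{x'}(N)\in(\pi,3\pi).\]

By Claim~\ref{ClaimSides} and continuity, $\theta_x(N)=\pi$. This contradicts \eqref{EqTails} and proves Theorem~\ref{ThSpeed}.\qed

\section{The rotation vectors of non-chaotic classes}\label{SecKatok}

Let $\Lam=\Lambda_1\cup\dots\cup\Lambda_m$ be the union of the laminations of the minimal non-closed classes, and $\dot\Lam=\dot\Lambda_1\cup\dots\cup\dot\Lambda_m$.

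\subsection{Proof of Theorem~\ref{ThKatok}}

The following lemma is essentially due to Katok \cite{Kat}. We prove it in the form that we need.

\begin{lemma}\label{LemIndep}
Let $\nu_1,\dots,\nu_k$ be distinct ergodic measures of the geodesic flow carried by $\dot\Lam$. If $\sum t_j[\nu_j]\in\R H_1(S,\Z)$, then all the $t_j$ vanish. Moreover $k\le g$.
\end{lemma}

\begin{proof}
The lift of $\sum t_j\nu_j$ to $T^1\D$ is the product of arclength with a $\G$-invariant, locally finite signed measure $\sigma$ on the set of leaves of $\wt\Lam$. No leaf is closed in $S$, so $\sigma$ has no atom. Hence the function
\[\Phi(p)=\int\big(\mathbf 1_{L(\ell)}(p)-\mathbf 1_{L(\ell)}(0)\big)\dd\sigma(\ell)\]
is continuous on $\D$. It is constant on each leaf and on each component of $\D\setminus\wt\Lam$. For $T\in\G$, the difference $\Phi\circ T-\Phi$ is constant and equal, up to sign, to the intersection number of $[T]$ with $\sum t_j[\nu_j]$.

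By hypothesis these numbers lie in $\kappa\Z$ for some $\kappa\ge0$. So $\Phi$ induces a continuous map $S\to\R/\kappa\Z$, which by minimality is constant on each $\Lambda_i$. Therefore $\Phi$ takes countably many values, and it is constant. All leaves cross a short transversal in the same direction, so the increments of $\Phi$ along short transversals determine $\sigma$. Thus $\sigma=0$. As distinct ergodic measures are mutually singular, the $t_j$ vanish.

In particular the classes $[\nu_j]$ are linearly independent. Each one is the limit of $[\beta_s]/s$, where $\beta_s$ is a segment of length $s$ of a typical leaf, closed up by a geodesic arc of bounded length. Two such loops, built on different leaves, cross $O(s)$ times. So the $[\nu_j]$ span an isotropic subspace for the intersection form, and $k\le g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThKatok}]
By Theorem~\ref{ThSpeed} and \eqref{EqRho}, the set $P(f)$ is of the form $\{\vartheta_1[\nu_1],\dots,\vartheta_k[\nu_k]\}$, where the $\vartheta_j$ are positive and the $\nu_j$ are distinct ergodic measures carried by $\dot\Lam$. Lemma~\ref{LemIndep} gives the first assertion.

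Measures with zero speed and measures of closed classes have their rotation vectors in $\R H_1(S,\Z)$. So a vector of $\rote(f)\setminus P(f)$ with irrational direction comes from a chaotic measure, and Theorem~\ref{ThChaos} applies.
\end{proof}

\subsection{Closed classes}

Let $c$ be the geodesic of a closed class, with a chosen orientation. Let $E(c)\subset\R$ consist of $0$ and of the numbers $\pm\vartheta_\mu$ for $\mu$ in the class, the sign being $+$ when the tracking geodesics have the orientation of $c$. By \eqref{EqRho}, the corresponding rotation vectors form the set $E(c)\,[c]/\operatorname{length}(c)$.

Let $\wt c$ be a lift of $c$ and $T$ a generator of its stabiliser. The quotient by $T$ of $\Db$ minus the ends of $\wt c$ is a closed annulus $\A$, on which $\wt f$ induces a homeomorphism $\wh f$ fixing the boundary pointwise. We measure rotation numbers in $\A$ with the lift $\wt f$ and the coordinate $\pr_{\wt c}$.

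\begin{lemma}\label{LemClosed}
The set $E(c)$ is the set of rotation numbers of the ergodic measures of $\wh f$. It is compact.
\end{lemma}

\begin{proof}
The boundary of $\A$ realises $0$. An ergodic measure of $\wh f$ with rotation number $r\ne0$ is carried by the interior, and projects to an ergodic measure $\mu$ of $f$. The lift of a typical orbit goes from one end of $\wt c$ to the other. By recurrence in $\A$, it is at bounded distance from $\wt c$ along a sequence of times. So $\vartheta_\mu=|r|$, the tracking geodesic is $c$, and $r\in E(c)$.

Conversely, let $\mu$ be in the class. The lifts of a typical point that are tracked by $\wt c$ form a single $T$-orbit. This defines a Borel map from $S$ to $\A$ intertwining $f$ and $\wh f$. It sends $\mu$ to an ergodic measure with rotation number $\pm\vartheta_\mu$.

Handel \cite[Theorem 0.1]{Han} proved that, for a homeomorphism of the closed annulus isotopic to the identity, the rotation numbers of points form a closed set, and that each of them is the rotation number of almost every point for some invariant measure. So $E(c)$ is closed. It is clearly bounded.
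\end{proof}

\subsection{Proof of Corollary~\ref{CoroCons}}

Let $\rho=\rho(\mu)$ be a nonzero element of $\rote(f)\setminus P(f)$. We show that $[0,\rho]\subset\overline{\rotp(f)}$. By Theorem~\ref{ThChaos}, we may suppose that $\mu$ is in a closed class, with geodesic $c$. Then $\wh f$ has recurrent points with rotation numbers $0$ and $r=\pm\vartheta_\mu$. By the Poincar\'e--Birkhoff theorem in the form of \cite[Theorem 2.1]{GLCP}, either $\wh f$ has periodic orbits with all rational rotation numbers strictly between these two (the length of $c$ being the unit), or some essential simple loop $\beta$ in the interior of $\A$ is disjoint from its image. In the first case we are done. Let us rule out the second.

Let $u$ be a smooth function on $\A$, equal to $0$ on one side and to $1$ on the other side of a thin collar of $\wt c/T$ that embeds in $S$. The form $\mathrm du$ defines a closed $1$-form $\eta$ on $S$, supported in the image of the collar. If $\wh\lambda$ is the lift of $\lambda$ to the interior of $\A$, then
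\[\langle\eta,\rho(\lambda)\rangle=\int(u\circ\wh f-u)\dd\wh\lambda.\]
No tracking geodesic crosses $c$, so the integrals of $\eta$ along segments of tracking geodesics are bounded. By \eqref{EqRho} and ergodic decomposition, the left-hand side vanishes.

The right-hand side does not change if we add to $u$ a bounded Borel function with compact support in the interior of $\A$. So we may replace $u$ by the indicator function of one side of $\beta$. The integral is then, up to sign, the measure of the region between $\beta$ and $\wh f^{-1}(\beta)$. It is nonzero because $\lambda$ has full support, a contradiction.\qed

\section{Realisation by a flow}\label{SecFlow}

Suppose that $f$ has no chaotic class. Let $c_1,\dots,c_l$ be the geodesics of the closed classes. By Lemma~\ref{LemIndep}, the set $\dot\Lam$ carries finitely many ergodic measures $\nu_1,\dots,\nu_k$ of the geodesic flow, and we view them as measures on $\Lam$. If $\nu_j=\nu_\mu$ for some $\mu\in\M(f)$, set $\vartheta_j=\vartheta_\mu$; this is well defined by Theorem~\ref{ThSpeed}. Otherwise set $\vartheta_j=0$. Then
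\begin{equation}\label{EqShape}
\rote(f)=\{0\}\cup\big\{\vartheta_j[\nu_j]\mid 1\le j\le k\big\}\cup\bigcup_{i=1}^l E(c_i)\frac{[c_i]}{\operatorname{length}(c_i)},
\end{equation}
which is compact by Lemma~\ref{LemClosed}. We first build a vector field with the right orbits, and then adjust its speed along $\Lam$.

\subsection{The vector field}

\begin{lemma}\label{LemField}
There is a Lipschitz vector field $Z$ on $S$, supported in an arbitrarily small neighbourhood of $\Lam$ and equal on $\Lam$ to the positive unit tangent field, such that every recurrent orbit outside $\Lam$ lifts to a recurrent orbit in $\D$.
\end{lemma}

\begin{proof}
The direction of the leaves of a geodesic lamination is a Lipschitz function of the point, and the orientation of $\Lam$ is continuous. So the unit tangent field extends to a Lipschitz field $Z_0$ on $S$.

The completion of $S\setminus\Lam$ is bounded by finitely many leaves, which form finitely many spikes \cite[Section 4]{CB}. From one point of each of these boundary leaves, draw a short orthogonal segment into the adjacent component. If these segments are short enough, they are pairwise disjoint and transverse to $Z_0$. Let $W$ be a thin enough open metric neighbourhood of $\Lam$. The segments cut $W\setminus\Lam$ into open discs, each containing one spike and adjacent to two segments. The two sides of a spike are oriented both towards its cusp or both away from it. So $Z_0$ points into the disc along both segments, or out of it along both.

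Multiply $Z_0$ by a nonnegative Lipschitz function, equal to $1$ on $\Lam$ and to $0$ outside $W$, to obtain $Z$. An orbit of $W\setminus\Lam$ that crosses a segment enters a disc that it never leaves, so it is not recurrent. Hence a recurrent orbit outside $\Lam$ is stationary or stays in one disc, and in both cases its lifts are recurrent.
\end{proof}

Choose disjoint collars of the geodesics $c_i$, away from the support of $Z$. On the collar of $c_i$, let $s$ be the projection on $c_i$ and $r\in[-\delta,\delta]$ the signed distance to $c_i$. Choose a piecewise linear function $v$ with $v(\pm\delta)=0$ whose image is the convex hull of $E(c_i)$, and redefine $Z$ on the collar by
\[Z=v(r)\,\partial_s+\operatorname{dist}\big(v(r),E(c_i)\big)\,\partial_r.\]
This field is Lipschitz and vanishes on the boundary of the collar. Since $E(c_i)$ is closed, its recurrent points are those of the circles on which $v(r)\in E(c_i)$. These circles turn at the speeds $v(r)$, which fill $E(c_i)$.

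\subsection{The time change}

Choose a point $p_i$ in each $\Lambda_i$. We use the convention $1/0=+\infty$.

\begin{lemma}\label{LemTime}
There is a continuous function $a:S\to(0,+\infty]$, equal to $1$ on the collars and infinite exactly at the points $p_i$, such that $\int a\dd\nu_j=1/\vartheta_j$ for all $j$, and such that $a$ is not integrable along any arc of leaf ending at some $p_i$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. The measures $\nu_j$ are mutually singular, give no mass to leaves, and each has some $\Lambda_i$ as its support. So for each $i$ and each large $n$, the open ball $B(p_i,1/n)$ contains a compact set with the following properties. It contains an arc of leaf centred at $p_i$. It is negligible for the $\nu_j$ with $\vartheta_j>0$. It has positive measure for the $\nu_j$ carried by $\Lambda_i$ with $\vartheta_j=0$.

Taking a large multiple of a Urysohn function for this set, we get a continuous function $b_{n,i}\ge0$, supported in the ball, such that:
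\begin{itemize}
\item $b_{n,i}(p_i)\ge1$, and $b_{n,i}$ has integral at least $1$ on each half of the arc;
\item $\int b_{n,i}\dd\nu_j\ge1$ if $\nu_j$ is carried by $\Lambda_i$ and $\vartheta_j=0$;
\item $\int b_{n,i}\dd\nu_j\le\varepsilon2^{-n}$ if $\vartheta_j>0$.
\end{itemize}
Let $b$ be the sum of the $b_{n,i}$ over all $i$ and all large $n$. This sum is locally finite away from the $p_i$, tends to $+\infty$ at each $p_i$, and vanishes on the collars. If $\varepsilon$ is small, then $\int b\dd\nu_j<1/\vartheta_j$ whenever $\vartheta_j>0$.

As $b_0$ ranges over the positive continuous functions on $\Lam$, the vectors $(\int b_0\dd\nu_j)_j$ form a convex cone in $(0,+\infty)^k$. By mutual singularity its closure contains the coordinate half-axes, so it is all of $(0,+\infty)^k$. Choose $b_0$ with $\int(b_0+b)\dd\nu_j=1/\vartheta_j$ whenever $\vartheta_j>0$. Extend it to a positive continuous function on $S$ equal to $1$ on the collars, and set $a=b_0+b$.
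\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThFlow}]
The vector field $Z/a$ is continuous. Its integral curves are reparametrised pieces of orbits of $Z$, and by the last property in Lemma~\ref{LemTime} they cannot reach or leave a point $p_i$ in finite time. So $Z/a$ is uniquely integrable and defines a continuous flow $(\varphi_t)$.

By Lemma~\ref{LemField} and Poincar\'e recurrence, an ergodic measure of this flow with positive speed is carried by a circle in a collar or by $\Lam\setminus\{p_1,\dots,p_m\}$. In the second case, dividing it by $a$ gives a finite ergodic measure of $Z$ on $\Lam$, that is, a multiple of some $\nu_j$. Thus the measures of the second type are exactly the measures $\vartheta_ja\,\nu_j$ with $\vartheta_j>0$. By Birkhoff's theorem, a $\nu_j$-typical leaf is then travelled at asymptotic speed $1/\int a\dd\nu_j=\vartheta_j$ in both time directions. So the ergodic rotation vectors of the flow form the set \eqref{EqShape}. They are also those of $\varphi_1$, because the ergodic measures of the flow are the averages over $t\in[0,1]$ of the ergodic measures of $\varphi_1$.

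Finally, let $\mu$ be an ergodic measure of $f$. If $\vartheta_\mu=0$, take for $\wt y$ a lift of a fixed point of the flow. If $\mu$ is in a closed class, take $\wt y$ on a suitable lift of the circle with the same signed speed. If $\nu_\mu=\nu_j$, Lemma~\ref{LemNull} shows that for $\mu$-a.e.~$x$ the flow travels along $\gamma_x$ at asymptotic speed $\vartheta_j=\vartheta_\mu$, and we take $\wt y=\wt\gamma_{\wt x}(0)$.
\end{proof}

\section{Segments with irrational slope on the torus}\label{SecTorus}

We use two classical facts. The rotation vectors of invariant measures lie in $\rot(F)$, and every extreme point of $\rot(F)$ is the rotation vector of an ergodic measure \cite{MZ}. A rational extreme point is the rotation vector of a periodic orbit \cite{Fra}.

\subsection{Proof of Corollary~\ref{CoroTorus}}

By \cite[Theorem C]{LCT}, the rational point is an endpoint. Replacing $f$ by a power and changing the lift, we may suppose that $\rot(F)=[0,v]$ and that $F$ has a fixed point, projecting to $x_0\in\T^2$. Composing with translations, we obtain an isotopy from the identity to $f$ that fixes $x_0$ and lifts to an isotopy ending at $F$.

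Send the two generators of $\pi_1(\T^2\setminus\{x_0\})$ to two distinct transpositions of the symmetric group $\Delta$ on three letters. This defines a regular cover $\pi:\Sigma\to\T^2$ with group $\Delta$, branched over $x_0$, where $\Sigma$ has genus $3$. The isotopy lifts to $\Sigma$, commutes with $\Delta$, and ends at some $f'\in\Homeo_0(\Sigma)$.

Let $\mu$ be an ergodic measure of $f$ with rotation vector $tv$, $t>0$, and let $\mu'$ be any ergodic measure of $f'$ projecting to it. Then $\pi_*\rho(\mu')=tv$, so $\rho(\mu')$ has irrational direction. The set $\rotp(f')$ projects to rational points of $[0,v]$, that is, to $0$. Hence $\rho(\mu')\notin\overline{\rotp(f')}$, and $\rho(\mu')\in P(f')$ by Theorem~\ref{ThKatok}. Averaging over $\Delta$, we get a $\Delta$-invariant class $\rho_t$ that projects to $tv$ and is a convex combination of elements of $P(f')$.

This applies in particular to $t=1$. The map $\pi_*$ is injective on $\Delta$-invariant real classes, so $\rho_t=t\rho_1$. As $P(f')$ is linearly independent, comparing the sums of the coefficients gives $t=1$.\qed

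\subsection{Ordering the orbits}

From now on, $f$, $F$ and $v$ are as in Theorem~\ref{ThUnbounded}. We identify $\R^2$ with $\C$ by a similarity sending $v$ to $1$, and write $s$ and $r$ for the real and imaginary parts. The lattice $\Z^2$ becomes a lattice $\Gamma$ on which $r$ is injective, with dense image. Let $(F_t)_{t\in\R}$ be the lift of an isotopy of $\T^2$, with $F_0=\mathrm{Id}$ and $F_{t+1}=F_t\circ F$.

By the main theorem of \cite{SST} and by \cite[Theorem 1.3]{LT} (both are recalled in the introduction of \cite{GT2}), there is $M>0$ such that for all $z\in\C$ and $n\ge0$,
\begin{equation}\label{EqTorusBounds}
|r(F^n(z)-z)|\le M,\qquad s(F^n(z)-z)\ge-M.
\end{equation}

For $c\in\R$, the open set $\bigcup_{n\in\Z}F^n(\{r>c\})$ is connected, because each of its terms contains $\{r>c+M\}$. Its complement contains $\{r\le c-M\}$. Let $A_c$ be the component of this complement containing $\{r\le c-M\}$, and let $U_c=\C\setminus A_c$. In a connected space, removing one component of the complement of a connected set leaves a connected set, so $U_c$ is connected. The sets $A_c$ are closed, $F$-invariant, increasing in $c$ and contained in $\{r\le c\}$. They satisfy $A_c+\gamma=A_{c+r(\gamma)}$ for $\gamma\in\Gamma$. Hence the function
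\[H(z)=\inf\{c\mid z\in A_c\}\]
is finite and lower semicontinuous, and satisfies $H\circ F=H$ and $H(z+\gamma)=H(z)+r(\gamma)$.

Call $z\in\C$ \emph{good} if there are $n_k\to+\infty$ and $\gamma_k\in\Gamma$ with $F^{n_k}(z)-\gamma_k\to z$ and $r(\gamma_k)\to0$, and if the same holds for a sequence tending to $-\infty$. The set of good points is invariant under $F$ and $\Gamma$.

\begin{lemma}\label{LemGood}
Good points are dense in $\C$, and the preimage of any minimal set of $f$ contains a good point.
\end{lemma}

\begin{proof}
Let $X$ be $\T^2$ or a minimal set. The points of $X$ that are recurrent in both time directions form a residual subset of $X$. So do the continuity points of the restriction to $X$ of the semicontinuous function induced by $H-r$. Let $z$ lift a point with both properties. If $F^{n_k}(z)-\gamma_k\to z$, then $H(z)-r(\gamma_k)=H(F^{n_k}(z)-\gamma_k)\to H(z)$. So $z$ is good.
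\end{proof}

Say that $x$ \emph{overtakes} $y$ if $s(F^n(x)-F^n(y))$ tends to $+\infty$ as $n\to+\infty$ and to $-\infty$ as $n\to-\infty$. By \eqref{EqTorusBounds}, the winding of $(F_t(x),F_t(y))_{t\in[m,n]}$ then has a limit $w(x,y)\in\pi+2\pi\Z$ as $m\to-\infty$ and $n\to+\infty$. The following is the counterpart of Lemma~\ref{LemWinding}.

\begin{lemma}\label{LemTorusWinding}
Let $x$ and $y$ be good points such that $x$ overtakes $y$. Then $w(x,y)=-\pi$ if $H(x)>H(y)$, and $w(x,y)=\pi$ if $H(x)<H(y)$.
\end{lemma}

\begin{proof}
Write $\{x,y\}=\{p,q\}$ with $H(q)<H(p)$; exchanging the two points of a pair does not change windings. Choose $H(q)<c<c'<H(p)$, so that $q\in A_c$ and $p\in U_{c'}\subset U_c$.

The set $A_c$ is connected and unbounded, so loops of $U_c$ have index $0$ around its points. Hence there is a continuous determination $\Theta(p',q')$ of $\arg(p'-q')$ on $U_c\times A_c$ that takes its values in $(0,\pi)$ when $r(p')>c$. Consider the winding of $(F_t(p'),F_t(q'))_{t\in[0,1]}$ minus $\Theta(F(p'),F(q'))-\Theta(p',q')$. This is a continuous function on the connected set $U_c\times A_c$, with values in $2\pi\Z$, and it vanishes when $r(p')$ is large. So it vanishes everywhere. Therefore the winding of our pair over $[m,n]$ is $\Theta_n-\Theta_m$, where $\Theta_n=\Theta(F^n(p),F^n(q))$.

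Choose a compact connected set $\beta\subset U_{c'}$, made of a disc centred at $p$ and of a path from $p$ to $\{r>c'\}$. Let $(n_k,\gamma_k)$ be one of the two sequences given by the fact that $p$ is good. For large $k$, the set $\beta+\gamma_k$ is contained in $U_c$, contains $F^{n_k}(p)$ and meets $\{r>c\}$. Its diameter does not depend on $k$.

If $s(F^{n_k}(p)-F^{n_k}(q))\to+\infty$, this set eventually lies in the half-plane $\{s>s(F^{n_k}(q))\}$. So $\Theta_{n_k}\in(-\pi/2,\pi/2)$, and $\Theta_{n_k}\to0$ by \eqref{EqTorusBounds}. In the same way, $\Theta_{n_k}\to\pi$ if $s(F^{n_k}(p)-F^{n_k}(q))\to-\infty$. Thus $w(x,y)=0-\pi$ if $p=x$, and $w(x,y)=\pi-0$ if $p=y$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThUnbounded}}

For integers $m\le n$, set
\[\lag(z;m,n)=(n-m)-s\big(F^n(z)-F^m(z)\big).\]
This quantity is additive in the interval $[m,n]$. Suppose that the theorem is false. Increasing $M$, we then have $\lag\ge-M$ everywhere. Define
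\begin{align*}
K&=\{z\mid\lag(z;m,n)\le M\text{ for all }m\le n\},\\
O&=\{z\mid\lag(z;m,n)>M+1\text{ for some }m\le n\}.
\end{align*}
These sets are disjoint, and invariant under $F$ and $\Gamma$. The set $K$ is closed. The set $O$ is open, and it is nonempty because $0\in\rot(F)$. We will show that $K$ is nonempty and that $O$ is closed, which is a contradiction.

\begin{claim}
The set $K$ contains a good point $x_0$.
\end{claim}

\begin{proof}
The $\Gamma$-periodic function $u(z)=\sup_{n\ge0}\big(-\lag(z;0,n)\big)$ has values in $[0,M]$, and satisfies $u(F(z))-u(z)\le\lag(z;0,1)$. Both sides have integral $0$ for a measure with rotation vector $v$, so they are equal almost everywhere. Along a typical orbit we get $\lag(z;m,n)=u(F^n(z))-u(F^m(z))\le M$. So $K$ is nonempty. Its projection contains a minimal set, and Lemma~\ref{LemGood} applies.
\end{proof}

\begin{claim}\label{ClaimLag}
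If $y\in O$ is good, then $\lag(y;0,n)$ and $\lag(y;-n,0)$ tend to $+\infty$. In particular, every point of $K$ overtakes $y$.
\end{claim}

\begin{proof}
By recurrence, there are infinitely many disjoint intervals of positive times on which the lag of $y$ exceeds $M+1$. If $[0,n]$ contains $j$ of them, then $\lag(y;0,n)\ge j(M+1)-(j+1)M=j-M$. Negative times are treated in the same way. The last assertion follows because $|\lag|\le M$ on $K$.
\end{proof}

\begin{claim}\label{ClaimConstant}
Every good point $y\in O$ is the centre of a disc $B\subset O$ such that $H(y')=H(y)$ for all good points $y'\in B$.
\end{claim}

\begin{proof}
Let $Q$ be the set of points $F^n(x_0)+\gamma$, with $n\in\Z$ and $\gamma\in\Gamma$, such that $|n+s(\gamma)|\le1$ and $|H(x_0)+r(\gamma)-H(y)|\le1$. It consists of good points of $K$. It is bounded, by \eqref{EqTorusBounds} and the definition of $K$. As $r(\Gamma)$ is dense, $H(Q)$ is dense in $[H(y)-1,H(y)+1]$.

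For $x\in Q$, $y'\in\C$ and $n\ge N\ge0$, we have
\[s\big(F^n(x)-F^n(y')\big)\ge s(x-y')+\lag(y';0,N)-2M,\]
and a symmetric inequality holds for $n\le-N$. By Claim~\ref{ClaimLag}, we can therefore choose $N$, and then a disc $B\subset O$ centred at $y$, such that for all $x\in Q$ and $y'\in B$, the number $s(F_t(x)-F_t(y'))$ is positive for all real $t\ge N$ and negative for all real $t\le-N$.

Fix $x\in Q$, and note that $x\notin B$. Let $\theta_{y'}$ be the determination of $\arg(F_t(x)-F_t(y'))$ with $\theta_{y'}(-N)\in(\pi/2,3\pi/2)$. By continuity, $\theta_{y'}(N)\in2\pi j+(-\pi/2,\pi/2)$ for an integer $j$ that does not depend on $y'\in B$. Hence $w(x,y')=2\pi j-\pi=w(x,y)$ for all good points $y'\in B$.

If such a point had $H(y')\ne H(y)$, we could choose $x\in Q$ with $H(x)$ strictly between these two values. Lemma~\ref{LemTorusWinding} would give $w(x,y')=-w(x,y)$, a contradiction.
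\end{proof}

Let $y\in O$ be good, with $F^{n_k}(y)-\gamma_k\to y$ and $n_k\to+\infty$. These points are good and have level $H(y)-r(\gamma_k)$. By Claim~\ref{ClaimConstant}, $r(\gamma_k)=0$ for large $k$, so $\gamma_k=0$ and $F^{n_k}(y)\to y$. Given $n\ge0$, apply the second inequality of \eqref{EqTorusBounds} between the times $n$ and $n_k$, and let $k$ tend to infinity. We obtain
\[s(F^n(y)-y)\le M\qquad\text{for all }n\ge0.\]
Good points are dense in $O$, so this inequality holds for all $y\in\overline O$. It implies $\lag(y;0,n)\ge n-M$, and hence $y\in O$. So $O$ is open, closed and nonempty, and $O=\C$. This contradicts the fact that $K$ is nonempty, and proves Theorem~\ref{ThUnbounded}.\qed

\end{document}
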